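\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbf{s}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}

\title[Exponential decay in a field of arbitrary sign]{Exponential decay for the critical planar Ising model in a magnetic field of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Ising model on $\Z^2$ at the critical temperature in a site-dependent field $g$, assuming only that $|g_x|\ge H$ for all $x$. We prove that the truncated two-point function is at most $C|x-y|^{-1/4}e^{-cH^2|x-y|}$, whatever the signs of $g$, and that the exponent $2$ is optimal. If the sign is constant on the squares of a grid whose mesh is at least a large multiple of $H^{-8/15}$, the rate improves to $H^{8/15}$, which is the rate found by Camia, Jiang and Newman for a constant field. This mesh is of optimal order. The main tool is a strict form of the Ding--Song--Sun inequality: any such field weakens boundary influence at least as much as a decrease of the coupling by $cH^2$.
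\end{abstract}
\maketitle

\section{Introduction}
In this paper we show that every magnetic field bounded away from zero gives the critical planar Ising model a positive mass, and we determine the order of the smallest mass that can occur. Camia, Jiang and Newman \cite{CJN20} proved that a constant field $H$ produces a mass of order $H^{8/15}$. We drop the assumptions that the field is constant and that it has one sign. Their rate persists if the sign changes only on the scale of the correlation length. For unrestricted signs the optimal rate is of order $H^2$. The upper bounds on the mass use different methods from the lower bounds and are proved in Appendix II.

\subsection{Overview}
Exponential decay in a constant field goes back to Lebowitz and Penrose \cite{LP68}. At the critical inverse temperature $\beta_c$ of $\Z^2$, Theorem 1 of \cite{CJN20} states that
\begin{equation}\label{eqCJN}
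0\le\langle\sigma_x;\sigma_y\rangle_H\le C|x-y|^{-1/4}e^{-cH^{8/15}|x-y|},\qquad 0<H\le1 .
\end{equation}
Other proofs were given by Klausen and Raoufi \cite{KR22} and by Jiang and Klausen \cite{JK25}. Ott \cite{Ott20} found the Ornstein--Zernike asymptotics for fixed $H>0$. Jiang and Klausen \cite{JK26} recently showed that the mass spectrum of the scaling limit is discrete below twice the gap. All of these works concern a field of one sign, which is the setting of the GHS inequality, the Lee--Yang theorem and the usual ghost vertex representations.

Much less is known when the sign varies. Fields of opposite signs screen each other, and correlations need not decrease when the field is multiplied by a factor larger than one \cite[Remark 1.4]{DSS23}. Ding, Song and Sun \cite{DSS23} proved that no field makes truncated correlations larger than they are at zero field; see \cite{ABBD26,Ho26} for extensions. At $\beta_c$ this gives the bound $C|x-y|^{-1/4}$, with no exponential factor. For independent Gaussian fields exponential decay was proved in \cite{DX21,AHP20}, and Ding, Huang and Xia \cite{DHX23} showed that at $\beta_c$ a field of strength $H$ is first felt at distances of order $H^{-8/7}$. These results depend on the randomness of the field. For the staggered field, renormalization group arguments predict a shift of the critical point of order $H^2$ \cite{Kau87}. We show that no arrangement of signs has a smaller effect than this.

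\subsection{Main results}
At $\beta_c$ every field $g:\Z^2\to\mathbb R$ has a unique Gibbs measure (Lemma \ref{lembasic}). We write $\langle\sigma_x;\sigma_y\rangle_g$ for the covariance of $\sigma_x$ and $\sigma_y$ under it. For $\ell\in\mathbb N$, the \emph{$\ell$-squares} are the sets $\ell v+\{0,\dots,\ell-1\}^2$ with $v\in\Z^2$.

\begin{theorem}\label{thmmain}
There exist $B_0,C_0,K_0\in(0,\infty)$ such that the following holds for every $H\in(0,1]$, every $g$ with $\inf_z|g_z|\ge H$, and all $x\ne y$.
\begin{enumerate}[(i)]
\item Whatever the signs of $g$,
\[0\le\langle\sigma_x;\sigma_y\rangle_g\le C_0|x-y|^{-1/4}e^{-B_0H^2|x-y|}.\]
\item If $g$ has constant sign on each $\ell$-square, for some $\ell\ge K_0H^{-8/15}$, then
\[0\le\langle\sigma_x;\sigma_y\rangle_g\le C_0|x-y|^{-1/4}e^{-B_0H^{8/15}|x-y|}.\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (ii) contains \eqref{eqCJN}. On $a\Z^2$ with $H=ha^{15/8}\le 1$, it gives the bound $C_0a^{1/4}|x-y|^{-1/4}e^{-B_0h^{8/15}|x-y|}$ whenever the sign is constant on the squares of a grid of Euclidean mesh at least $K_0h^{-8/15}$.
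\end{remark}

Both parts are optimal in the following sense.

\begin{theorem}\label{thmopt}
There exist $c,C\in(0,\infty)$ such that the following holds for every $H\in(0,1]$.
\begin{enumerate}[(i)]
\item There is $g\in\{-H,H\}^{\Z^2}$ with
$\liminf_{n\to\infty}n^{-1}\log\langle\sigma_0;\sigma_{(n,0)}\rangle_g\ge-CH^2$.
\item If $\ell\le cH^{-8/15}$, there are $g\in\{-H,H\}^{\Z^2}$, constant on each $\ell$-square, and an integer $L\ge c(H\ell)^{-8/7}$ with $\langle\sigma_0;\sigma_{(L,0)}\rangle_g\ge cL^{-1/4}$.
\end{enumerate}
\end{theorem}

Since $(H\ell)^{8/7}=(\ell H^{8/15})^{8/7}H^{8/15}$, the conclusion of Theorem \ref{thmmain}(ii) fails, for any choice of $B_0$ and $C_0$, when $\ell H^{8/15}$ is small enough.

Let the mass $M(g)$ be the supremum of the $m\ge0$ for which $e^{m|x-y|}\langle\sigma_x;\sigma_y\rangle_g$ is bounded in $x,y$. Part (i) of the two theorems gives:

\begin{corollary}
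There exist $c,C\in(0,\infty)$ such that, for all $H\in(0,1]$,
\[cH^2\le\inf\big\{M(g):\ \inf\nolimits_z|g_z|\ge H\big\}\le CH^2 .\]
\end{corollary}

We deduce Theorem \ref{thmmain}(i) from a comparison that also holds away from $\beta_c$. Here $\Lambda_n=[-n,n]^2\cap\Z^2$, and the superscript denotes the boundary condition.

\begin{theorem}\label{thmcomp}
There exist $c_1,C_1\in(0,\infty)$ such that for all $\beta\in[\beta_c/2,2\beta_c]$, $H\in(0,1]$, $n\ge7$ and $g$ with $\inf_z|g_z|\ge H$,
\[\tfrac12\big(\langle\sigma_0\rangle^+_{\Lambda_n,\beta,g}-\langle\sigma_0\rangle^-_{\Lambda_n,\beta,g}\big)\le C_1\langle\sigma_0\rangle^+_{\Lambda_{n-6},\,\beta-c_1H^2,\,0}.\]
\end{theorem}

In particular, uniqueness and exponential decay persist slightly below the critical temperature, up to $\beta<\beta_c+c_1H^2$.

\begin{remark}
We do not determine the optimal rate when $1\ll\ell<K_0H^{-8/15}$. In that range we have only the lower bound $cH^2$ and the upper bound that follows from Theorem \ref{thmopt}(ii). Heuristically, each $\ell$-square acts as a thermal perturbation of size $(H\ell^{15/8})^2$. This suggests the rate $\min\{H^{8/15},H^2\ell^{11/4}\}$, which we leave as a conjecture.
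\end{remark}

\subsection{Description of the proofs}
To prove Theorem \ref{thmcomp} we examine the edges leaving the boundary one at a time. The pair of measures with plus and minus boundary conditions is a mixture of two such pairs (Lemma \ref{lemsplit}). In one, the end of the edge has joined the boundary. In the other, the edge is deleted and the field at its end has changed. Induction through such a mixture is the idea of \cite{DSS23}. We use an exact form of it, in which the weight of the first pair is explicit.

We run the same induction against a zero-field model whose couplings are lowered by $\eta$ away from the boundary. As the boundary advances, the lowered couplings near it must be restored, at a cost of order $\eta$. To pay for this we let the boundary surround an untouched site $z$ on three sides. The spin at $z$ can then be summed out, and $|g_z|\ge H$ yields a gain of order $H^2$ that the other fields cannot cancel. This local surgery is in the spirit of Aizenman and Grimmett \cite{AG91}.

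For Theorem \ref{thmmain}(ii), an estimate of \cite{CJN20} decouples the interiors of the squares, and \cite{DSS23} decouples the channels between them. The two are combined by disagreement percolation \cite{vdB93}. For Theorem \ref{thmopt} we draw the field as a noisy observation of a zero-field sample, as on the Nishimori line \cite{Nis01}, and show that it reveals little about the sample.

\section{Preliminary definitions and results}
\subsection{The Ising model}
On a finite graph with couplings $J_{uv}\ge0$ and real fields $g_u$, the Ising measure gives $\sigma$ a weight proportional to
$\exp(\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_ug_u\sigma_u)$.
Unless stated otherwise, the graph is a subgraph of $\Z^2$ and $J\equiv\beta_c$. Frozen spins may be regarded as additional fields on their neighbours. We use the Markov property and the FKG inequality, which hold for all real fields, without further comment.

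We write $\Lambda_n(x)=x+\Lambda_n$, $d$ for graph distance in $\Z^2$, and $\osc f=\max f-\min f$. The letters $c,C$ denote positive absolute constants that may change from line to line. The results we quote are stated as Theorems \ref{kDSS}--\ref{kSL} in Appendix I. Let
\[\Delta_n(x):=\tfrac12\big(\langle\sigma_x\rangle^+_{\Lambda_n(x)}-\langle\sigma_x\rangle^-_{\Lambda_n(x)}\big).\]
For disjoint vertex sets $A,S$ of a finite graph, let $\theta(A,S)$ be the zero-field correlation between $A$ and $S$ at $\beta_c$, after each has been contracted to one vertex. Equivalently, $\theta(A,S)$ is the critical FK probability that the two contracted vertices are connected.

\subsection{Basic properties}
In this subsection the couplings lie in $[0,\beta_c]$ and the field is arbitrary.

\begin{lemma}\label{lembasic}
We have $\Delta_n(x)\le Cn^{-1/8}$, and the Gibbs measure is unique. If $\Lambda_n(x)$ and $\Lambda_n(y)$ are at distance at least $2$, then
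$0\le\langle\sigma_x;\sigma_y\rangle\le\Delta_n(x)\Delta_n(y)$.
\end{lemma}
\begin{proof}
The first bound follows from Theorems \ref{kDSS} and \ref{kcrit}(a) and Griffiths' inequality, and it implies uniqueness. Given the spins outside the two boxes, $\sigma_x$ and $\sigma_y$ are independent. Their conditional means lie in intervals of lengths $2\Delta_n(x)$ and $2\Delta_n(y)$, which gives the upper bound on the covariance. The lower bound is FKG.
\end{proof}

The argument for the next lemma is essentially that of \cite{BCS26}; compare also \cite[Proposition 2.4]{JK26}. Let $\mathcal Z(\xi,\alpha)$ be the partition function with spins $\xi$ on $S$ and $\alpha$ on $A$.

\begin{lemma}\label{lemratio}
With $\theta=\theta(A,S)$, for all $\xi,\xi',\alpha,\alpha'$,
\[\frac{\mathcal Z(\xi,\alpha)\mathcal Z(\xi',\alpha')}{\mathcal Z(\xi,\alpha')\mathcal Z(\xi',\alpha)}\le\Big(\frac{1+\theta}{1-\theta}\Big)^4 .\]
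The same bound holds for the ratio of the conditional probabilities of $\alpha$ given $\xi$ and given $\xi'$.
\end{lemma}
\begin{proof}
Let $e^{4D}=\mathcal Z(+,+)\mathcal Z(-,-)/(\mathcal Z(+,-)\mathcal Z(-,+))$. Contract $A$ and $S$. For a suitable field at the vertex $A$, its mean spin is $\pm\tanh D$ when $S$ has spin $\pm$. Hence $\tanh D\le\theta$ by Theorem \ref{kDSS} and Griffiths' inequality.

By the FKG lattice condition, $\alpha\mapsto\log\mathcal Z(\xi,\alpha)-\log\mathcal Z(-,\alpha)$ is increasing, and its oscillation is largest for $\xi=+$, where it equals $4D$. Subtracting two such functions bounds the cross ratio by $e^{8D}$. The last claim follows because a ratio of two probability mass functions takes a value at most $1$.
\end{proof}

Together with Theorem \ref{kcrit}(b), this shows that for $r\ge2s\ge2$ the laws $\mu^\xi,\mu^{\xi'}$ of $\sigma_{\Lambda_s}$ under two boundary conditions outside $\Lambda_r$ satisfy
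\begin{equation}\label{eqratio}
\mu^\xi\le\big(1+C(s/r)^{1/8}\big)\mu^{\xi'} .
\end{equation}

\section{Exponential decay for arbitrary signs}
Fix $\beta\in[\beta_c/2,2\beta_c]$, $H\in(0,1]$, $\eta\in(0,\beta_c/4]$ and a finite set $V\subset\Z^2$. The constants in this section do not depend on these choices.

A \emph{state} is a triple $\s=(E,S,g)$, where $E$ is a set of lattice edges in $V$, $S\subseteq V$ and $g\in\mathbb R^V$. Its \emph{size} is the number of edges of $E$ with an endpoint outside $S$. Let $\mu^\pm_\s$ be the Ising measure on $(V,E)$ with coupling $\beta$, field $g$ and spins $\pm1$ on $S$. For $Z\subseteq V$, let $\nu_{\s,Z}$ be the zero-field measure on $(V,E)$ with spins $+1$ on $S$, coupling $\beta-\eta$ on the edges meeting $Z$, and coupling $\beta$ on the others. For a \emph{target} $o\in V$, set
\[\Delta_\s(o)=\tfrac12\big(\mu^+_\s(\sigma_o)-\mu^-_\s(\sigma_o)\big),\quad U_{\s,Z}(o)=\nu_{\s,Z}(\sigma_o),\quad\delta_{\s,Z}(o)=U_{\s,Z}(o)-\Delta_\s(o).\]
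Let $B(z)=\{y\in\Z^2:d(y,z)\le6\}$.

\begin{definition}
$Z$ is \emph{admissible} for $(\s,o)$ if, for every $z\in Z$, we have $|g_z|\ge H$, $d(z,o)\ge6$ and $B(z)\subseteq V\setminus S$, and $E$ contains all lattice edges inside $B(z)$.
\end{definition}

\begin{proposition}\label{propcomp}
There is $c_1>0$ such that, with $\eta=c_1H^2$, we have $\delta_{\s,Z}(o)\ge0$ whenever $Z$ is admissible for $(\s,o)$.
\end{proposition}

If $o\in S$ then $\delta_{\s,Z}(o)=0$, so we may always assume $o\notin S$.

\subsection{Splitting along one edge}
For $x\notin S$, let $P=\mu^+_\s(\sigma_x=1)$ and $Q=\mu^-_\s(\sigma_x=-1)$, and define
\[D_\s(x)=\frac14\log\frac{PQ}{(1-P)(1-Q)},\qquad D'_{\s,Z}(x)=\artanh U_{\s,Z}(x).\]
Thus $D_\s(x)\ge0$ is half the difference of the effective fields at $x$ under $\mu_\s^+$ and $\mu_\s^-$. It does not depend on $g_x$, and $\max_{g_x}\Delta_\s(x)=\tanh D_\s(x)$. Consequently,
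\begin{equation}\label{eqD}
\text{if }\delta_{\s,Z}(x)\ge0\text{ for every value of }g_x,\text{ then }D_\s(x)\le D'_{\s,Z}(x).
\end{equation}
Put $\rho(D)=(1-e^{-2\beta})/(1+e^{-2D})$.

\begin{lemma}\label{lemsplit}
Let $ux\in E$ with $u\in S$, $x\notin S$ and $u,x\notin Z$. There are $0<p\le\rho(D_\s(x))$ and a field $\tilde g$, equal to $g$ off $x$, with the following property. If $\s_1=(E,S\cup\{x\},g)$, $\s_0=(E\setminus\{ux\},S,\tilde g)$ and $p'=\rho(D'_{\s,Z}(x))$, then
\[\mu^\pm_\s=p\,\mu^\pm_{\s_1}+(1-p)\mu^\pm_{\s_0},\qquad\nu_{\s,Z}=p'\nu_{\s_1,Z}+(1-p')\nu_{\s_0,Z}.\]
\end{lemma}
\begin{proof}
Let $p\in(0,\min\{P,Q\})$ solve
\begin{equation}\label{eqp}
(1-p/P)(1-p/Q)=e^{-4\beta}.
\end{equation}
The measure $(\mu^+_\s-p\mu^+_{\s_1})/(1-p)$ is obtained from $\mu^+_\s$ by multiplying the weight of $\{\sigma_x=1\}$ by $1-p/P$. It is therefore the plus measure on $E\setminus\{ux\}$ with field $g_x+\beta+\frac12\log(1-p/P)$ at $x$. Likewise, $(\mu^-_\s-p\mu^-_{\s_1})/(1-p)$ is the minus measure on $E\setminus\{ux\}$ with field $g_x-\beta-\frac12\log(1-p/Q)$ at $x$. By \eqref{eqp} these two fields are equal, and we call their value $\tilde g_x$.

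Since $1/P+1/Q\ge2/\sqrt{PQ}$, equation \eqref{eqp} gives $p\le(1-e^{-2\beta})\sqrt{PQ}$. By Cauchy--Schwarz,
\[(1+e^{-2D_\s(x)})\sqrt{PQ}=\sqrt{PQ}+\sqrt{(1-P)(1-Q)}\le1 .\]
Hence $p\le\rho(D_\s(x))$. The same computation applies to the zero-field model. There $P=Q$, so both inequalities are equalities and the new field is $0$.
\end{proof}

Fix $o$ and $Z$, and let the subscripts $0,1$ refer to $\s_0,\s_1$. The lemma gives
\begin{align}
\delta&=p\,\delta_1+(1-p)\delta_0+(p'-p)(U_1-U_0)\label{eqone}\\
&=p'\delta_1+(1-p')\delta_0+(p'-p)(\Delta_1-\Delta_0).\label{eqtwo}
\end{align}
By FKG,
\begin{equation}\label{eqinc}
\Delta_1\ge\Delta_0,\qquad U_1-U_0\ge U_1-U\ge\tfrac12\Cov_{\nu_{\s,Z}}(\sigma_o,\sigma_x)\ge0 .
\end{equation}
Deleting $ux$ lowers both $D_\s(x)$ and $D'_{\s,Z}(x)$ by $\beta$. So \eqref{eqD} shows that
\begin{equation}\label{eqpp}
\text{if }\delta_{\s_0,Z}(x)\ge0\text{ for every value of the field at }x,\text{ then }p\le p'.
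\end{equation}

\subsection{Local changes at zero field}
Let $\nu=\nu_{\s,Z}$ and $o\notin S$. For $y\notin S$ and $A\subseteq V\setminus S$, put
\[I(y)=\Cov_\nu(\sigma_o,\sigma_y),\qquad O(A)=\nu(\sigma_o\mid\sigma_A\equiv1)-\nu(\sigma_o\mid\sigma_A\equiv-1).\]

\begin{lemma}\label{lemlocal}
Let $|A|\le N$. The constants $C_N$ below depend only on $N$.
\begin{enumerate}[(a)]
\item Changing the couplings of edges inside $A$ by at most $\eta$ changes $\nu(\sigma_o)$ by at most $C_N\eta\sum_{y\in A}I(y)$.
\item If $A$ is connected by edges of $E$, then $I(y)\le O(A)\le C_NI(y)$ for every $y\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a function $f$ of $\sigma_A$, both functions $(\osc f)\sum_{y\in A}\sigma_y\pm f$ are increasing. Hence
\begin{equation}\label{eqf}
|\Cov_\nu(\sigma_o,f)|\le(\osc f)\sum_{y\in A}I(y).
\end{equation}
The change in (a) equals $\Cov_\nu(\sigma_o,e^W)/\nu(e^W)$ for a function $W$ of $\sigma_A$ with $|W|\le 2N\eta$. This proves (a).

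Next, $I(y)\ge cI(y')$ whenever $yy'\in E$ and $y,y'\notin S$. If $y=o$, this holds because $\sigma_o$ has variance at least $c$. Otherwise we may replace $\sigma_y$ in $I(y)$ by its conditional mean $\tanh(\sum_vJ_{yv}\sigma_v)$, and this function minus $c\sigma_{y'}$ is increasing.

Now $O(A)=\Cov_\nu(\sigma_o,f)$ for
$f=1_{\{\sigma_A\equiv1\}}/\nu(\sigma_A\equiv1)-1_{\{\sigma_A\equiv-1\}}/\nu(\sigma_A\equiv-1)$,
and $|f|\le C_N$. The upper bound in (b) follows from \eqref{eqf} and the previous paragraph. For the lower bound, replace $\sigma_o$ in $I(y)$ by $\nu(\sigma_o\mid\sigma_A)$, whose oscillation is $O(A)$.
\end{proof}

\subsection{The gain from an untouched site}
The next lemma allows the balls $B(z)$ to touch $S$ at one vertex. It is the only place where $|g_z|\ge H$ is used.

\begin{lemma}\label{lemgain}
There is $c_1\in(0,\beta_c/4]$ such that the following holds with $\eta=c_1H^2$, for every $m$. Suppose Proposition \ref{propcomp} holds for all states of size at most $m$. Let $\s=(E,S,g)$ have size at most $m$, and let $x\in S$. If $Z$ is admissible for $((E,S\setminus\{x\},g),o)$ and $d(x,Z)\ge6$, then $\delta_{\s,Z}(o)\ge0$.
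\end{lemma}
\begin{proof}
The set $Z_0=\{z\in Z:d(z,x)>6\}$ is admissible for $(\s,o)$, so we may assume $Z_0\ne Z$. Let $I$ and $O$ refer to $\nu_{\s,Z_0}$. Among the at most $24$ sites of $Z\setminus Z_0$, choose $z$ with $I(z)$ maximal. Put
\[\tilde Z=\{z'\in Z_0:d(z',z)\ge12\},\qquad A=\big(B(z)\setminus\{x\}\big)\cup\bigcup_{z'\in Z_0\setminus\tilde Z}B(z').\]
The set $A$ is disjoint from $S$, has bounded size, and is connected by edges of $E$.

\emph{(1) The cost.} Apply Lemma \ref{lemlocal} to pass from $Z_0$ to $Z$, using the maximality of $I(z)$. Apply it again to pass from $Z_0$ to $\tilde Z$, which only changes couplings inside $A$. This gives
\begin{equation}\label{eqcost}
U_{\s,\tilde Z}(o)-U_{\s,Z}(o)\le C\eta I(z).
\end{equation}

\emph{(2) Surrounding $z$.} By the symmetries of $\Z^2$, we may choose coordinates with $z=(0,0)$ and $x=(a,b)$, where $a\ge b\ge0$ and $a+b=6$. Let $w=(0,-1)$, $r=(-1,-1)$ and
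\[R=\{(i,b):1\le i<a\}\cup\{(1,j):0\le j\le b\}\cup\{(1,1),(0,1),(-1,1),(-1,0),r\}.\]
In each of the four cases $b=0,1,2,3$, one checks the following.
\begin{itemize}
\item All sites of $R$ are within distance $5$ of $z$. In particular $o\notin R$.
\item $R$ contains every neighbour of $z$ except $w$, and contains neither $z$ nor $w$.
\item Both $R\cup\{x\}$ and $B(z)\setminus(R\cup\{x\})$ are connected.
\end{itemize}
A path entering $B(z)$ from outside first meets it at distance $6$ from $z$, so outside $R$. It follows that $A\setminus R$ is connected as well.

The balls around the sites of $\tilde Z$ avoid all sites within distance $5$ of $z$. Hence $\tilde Z$ remains admissible if we add such sites to $S$, delete edges incident to them, change their fields, or take one of them as the target. These operations do not increase the size, so Proposition \ref{propcomp} applies to all the resulting states.

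Add the sites of $R$ to $S$ one at a time by Lemma \ref{lemsplit}, each along an edge from $x$ or from an earlier site. At each step $\delta_0\ge0$, and $p\le p'$ by \eqref{eqpp}. Thus \eqref{eqtwo} and \eqref{eqinc} give $\delta\ge p'\delta_1\ge\frac12(1-e^{-2\beta})\delta_1$. With $\s^*=(E,S\cup R,g)$, we obtain
\begin{equation}\label{eqwalk}
\delta_{\s,\tilde Z}(o)\ge c\,\delta_{\s^*,\tilde Z}(o).
\end{equation}

\emph{(3) The gain.} In $\s^*$ three neighbours of $z$ are frozen, so $\sigma_z$ can be summed out. Let $u(t)=\artanh(\tanh\beta\tanh t)$. Let $\hat\s$ be $\s^*$ with the edge $zw$ deleted. Then
\begin{align*}
D_{\s^*}(w)&=D_{\hat\s}(w)+\tfrac12\big(u(g_z+3\beta)-u(g_z-3\beta)\big),\\
D'_{\s^*,\tilde Z}(w)&=D'_{\hat\s,\tilde Z}(w)+u(3\beta),
\end{align*}
and $D_{\hat\s}(w)\le D'_{\hat\s,\tilde Z}(w)$ by \eqref{eqD}. The function
\[\psi(t)=u(3\beta)-\tfrac12\big(u(t+3\beta)-u(t-3\beta)\big)\]
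is even and vanishes at $0$. Since $u'(t)=\sinh2\beta/(\cosh2\beta+\cosh2t)$, we have $\psi'\ge0$ on $[0,\infty)$ and $\psi'(t)\ge ct$ on $[0,1]$. Therefore
\[D'_{\s^*,\tilde Z}(w)-D_{\s^*}(w)\ge\psi(g_z)\ge cH^2 .\]

Now split $\s^*$ along the edge $rw$. As $0\le D_{\s^*}(w)\le D'_{\s^*,\tilde Z}(w)\le4\beta$, we get $p'-p\ge cH^2$. Also $\delta_0,\delta_1\ge0$. Writing $I^*$ and $O^*$ for the quantities attached to $\nu_{\s^*,\tilde Z}$, we conclude from \eqref{eqone} and \eqref{eqinc} that
\begin{equation}\label{eqgain}
\delta_{\s^*,\tilde Z}(o)\ge cH^2I^*(w).
\end{equation}

\emph{(4) Comparing the two.} The number $O(A)$ does not depend on the couplings inside $A$. All neighbours of $R$ lie in $A\cup\{x\}$ and $o\notin R$, so it does not depend on the spins prescribed on $R$ either. Hence $O(A)=O^*(A\setminus R)$, and Lemma \ref{lemlocal}(b) gives
\[I(z)\le O(A)=O^*(A\setminus R)\le CI^*(w).\]
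Together with \eqref{eqcost}, \eqref{eqwalk} and \eqref{eqgain}, this yields $\delta_{\s,Z}(o)\ge(cH^2-C\eta)I(z)$. The constants do not depend on $\eta$ or $m$, so a small $c_1$ suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcomp}]
We use induction on the size, for all targets, fields and admissible sets at once. If no edge of $E$ joins $S$ to $V\setminus S$, then $\Delta_\s(o)=U_{\s,Z}(o)=0$.

Otherwise, split along such an edge $ux$. Admissibility gives $d(u,Z)\ge7$, so $d(x,Z)\ge6$. Both $\s_0$ and $\s_1$ have smaller size. The set $Z$ is admissible for $(\s_0,o)$ and for $(\s_0,x)$, whatever the field at $x$. Hence $\delta_0\ge0$, and $p\le p'$ by \eqref{eqpp}. Lemma \ref{lemgain} gives $\delta_1\ge0$. Now \eqref{eqone} and \eqref{eqinc} give $\delta\ge0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmcomp} and \ref{thmmain}(i)}
\begin{proof}[Proof of Theorem \ref{thmcomp}]
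Apply Proposition \ref{propcomp} with $V=\Lambda_{n+1}$, all its edges, $S=V\setminus\Lambda_n$, $o=0$ and $Z=\{z\in\Lambda_{n-6}:d(z,0)\ge6\}$. Freezing the spins outside $\Lambda_{n-6}$ to $+1$ increases $U_{\s,Z}(0)$. All but a bounded number of the remaining edges then have coupling $\beta-c_1H^2$. In the FK representation the magnetization is a probability, and changing these few couplings alters it by a bounded factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}(i)]
Theorems \ref{thmcomp} and \ref{knear} give, for all $x$ and $n\ge1$,
\begin{equation}\label{eqdecay}
\Delta_n(x)\le Cn^{-1/8}e^{-cH^2n}.
\end{equation}
Apply Lemma \ref{lembasic} with $n=\lfloor|x-y|/4\rfloor$. For $|x-y|<4$ the bound holds once $C_0$ is large.
\end{proof}

\section{Exponential decay for slowly changing signs}
Let $\lambda=\lceil H^{-8/15}\rceil$. Let $k$ be a large absolute constant, an integer to be chosen below, and set $K_0=2k^2$ and $w=k\lambda$. Assume the hypothesis of Theorem \ref{thmmain}(ii).

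Subdividing the $\ell$-squares, we obtain a product grid of rectangular \emph{cells} with sides in $[k^2\lambda,2k^2\lambda]$, on each of which $g$ has constant sign. The \emph{core} of a cell consists of its sites at distance more than $w$ from its complement. Between two neighbouring cores lies a rectangular \emph{channel} of width $2w$, whose long sides border these cores. Its \emph{plug} is its middle cross-section. The complement of the cores and plugs falls into cross-shaped components, which we call \emph{crosses}. Each cross is bordered by four cores and four plugs.

\begin{lemma}\label{lempieces}
For large $k$, the following total variation distances are at most $\varepsilon:=Cke^{-ck}$.
\begin{enumerate}[(a)]
\item The distance between the laws on a core given any two configurations outside its cell.
\item The distance between the laws on a plug given any two configurations outside its channel that agree on the two adjacent cores.
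\end{enumerate}
\end{lemma}
\begin{proof}
(a) By spin flip, assume $g\ge H$ on the cell. It suffices to compare an arbitrary boundary condition with the minus one. Couple the two measures monotonically, revealing sites from the outside and only next to existing disagreements, as in \cite{vdB93}. The configurations can then differ on the core only if, in the lower one, a path of minus spins joins the exterior of the cell to the core. This event is decreasing, so we may take $g\equiv H$.

Let $q=\lfloor w/10\rfloor$. Cover the sites at distance $\lfloor w/2\rfloor$ from the exterior by $Ck$ boxes $\Lambda_q(z)$ centred at such sites. Each $\Lambda_{4q}(z)$ lies in the cell. The minus path excludes a plus circuit in one of the annuli $\Lambda_{2q}(z)\setminus\Lambda_q(z)$. By \eqref{eqratio}, the probability that a given annulus has no plus circuit is at most $C$ times its value in infinite volume. By Theorem \ref{kCJN}, the latter is at most $e^{-ck}$.

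(b) The two cores act as the same field on the channel in both measures. Apply Lemma \ref{lemratio} in the channel, with $A$ the plug and $S$ the two extreme cross-sections. The aspect ratio is at least $ck$, so $\theta\le Ce^{-ck}$ by Theorem \ref{kcrit}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}(ii)]
Fix $x$ and $n\ge10k^2\lambda$. Let $W$ be the union of the cells contained in $\Lambda_n(x)$, and take two boundary conditions outside $W$. A \emph{piece} is a core or plug contained in $W$. We couple the two measures by revealing pieces one at a time, each with an optimal coupling of its conditional laws. A plug is always revealed after its two cores. Call a revealed piece \emph{faulty} if the two configurations differ on it.

First reveal all pieces bordering a cross that is not contained in $W$. Whenever a piece is faulty, reveal all pieces bordering the crosses that it borders. When this process stops, non-faulty pieces separate the exterior, the faulty pieces and the crosses just mentioned from the rest of $W$. On the rest we let the two configurations coincide.

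Call a faulty piece \emph{primary} if it is a core, or a plug whose two cores are not faulty. When a core is revealed, nothing else in its cell has been revealed. The same holds for a plug and its channel. By Lemma \ref{lempieces}, each piece is therefore primary with conditional probability at most $\varepsilon$, given the past. So any $j$ given pieces are all primary with probability at most $\varepsilon^j$.

Every faulty piece is primary or adjacent to a primary one. Hence a disagreement in $\Lambda_{2\lambda}(x)$ requires a chain of distinct primary pieces, with steps of a bounded number of cells, leading from near $x$ to near the boundary of $W$. There are at most $C^j$ possible chains of length $j$ starting near $x$. Fix $k$ so that $C\varepsilon\le1/2$. A disagreement in $\Lambda_{2\lambda}(x)$ then has probability at most $Ce^{-cn/\lambda}$.

Conditioning on the spins outside $\Lambda_\lambda(x)$ and using Lemma \ref{lembasic}, we get
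\[\Delta_n(x)\le C\Delta_\lambda(x)e^{-cn/\lambda}\le C\lambda^{-1/8}e^{-cn/\lambda}\le C'n^{-1/8}e^{-cn/(2\lambda)} .\]
For $n<10k^2\lambda$ the last bound follows from Lemma \ref{lembasic} alone. The covariance bound in that lemma completes the proof.
\end{proof}

\section*{Appendix I: Some key ingredients}
We state here the results that we quote.

\begin{known}[{\cite[Theorem 1.1]{DSS23}}]\label{kDSS}
Consider a ferromagnet on a finite graph, a vertex set $S$, a vertex $o$, and a field $g$ with values in $[-\infty,\infty]$ that is finite on $S$. Then
\[\tfrac12\big(\langle\sigma_o\mid\sigma_S\equiv1\rangle_g-\langle\sigma_o\mid\sigma_S\equiv-1\rangle_g\big)\le\langle\sigma_o\mid\sigma_S\equiv1\rangle_0 .\]
\end{known}

The next estimates are standard consequences of the RSW, one-arm and two-point bounds of \cite{DHN11}, together with quasi-multiplicativity \cite{CDH16}.

\begin{known}\label{kcrit}
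At $\beta_c$ and zero field, the following hold.
\begin{enumerate}[(a)]
\item $\langle\sigma_0\rangle^+_{\Lambda_n}\le Cn^{-1/8}$. With free boundary condition, $\langle\sigma_x\sigma_y\rangle_\Lambda\le C|x-y|^{-1/4}$, and $\langle\sigma_x\sigma_y\rangle_\Lambda\ge c|x-y|^{-1/4}$ if $\Lambda\supseteq\Lambda_{2|x-y|}(x)$.
\item In $\Lambda_{r+1}$ with $r\ge2s\ge2$, $\theta(\Lambda_s,\Lambda_{r+1}\setminus\Lambda_r)\le\min\{1-c,C(s/r)^{1/8}\}$.
\item In an $n\times s$ rectangle with $n\ge s\ge2$, $\theta\le Ce^{-cn/s}$ between the middle cross-section and the union of the short sides, and $1-\theta\ge e^{-Cn/s}$ between the two long sides.
\end{enumerate}
\end{known}

The following bounds come from \cite[Proposition 2.13]{DM22} with Theorem \ref{kcrit}(a), and from \cite[Theorem 1.1]{DAM25}. We also use that the correlation length at $\beta_c-t$ is of order $1/t$ \cite{MW73}.

\begin{known}\label{knear}
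For $0<t\le\beta_c/2$ and zero field, $\langle\sigma_0\rangle^+_{\Lambda_n,\beta_c-t}\le Cn^{-1/8}e^{-ctn}$. If $tn\ge C$, then $\langle\sigma_0\sigma_{(n,0)}\rangle_{\beta_c-t}\ge cn^{-1/4}e^{-Ctn}$.
\end{known}

The next result is Proposition 2 of \cite{CJN20} (arXiv numbering) with $h=1$ and $a=H^{8/15}$, read through the Edwards--Sokal coupling. It extends from small $H$ to all $H\le1$ by monotonicity.

\begin{known}\label{kCJN}
At $\beta_c$ with constant field $H\in(0,1]$, and for $q\ge CH^{-8/15}$, the annulus $\Lambda_{2q}\setminus\Lambda_q$ contains a circuit of plus spins around $\Lambda_q$ with probability at least $1-e^{-cqH^{8/15}}$.
\end{known}

\begin{known}[Simon--Lieb inequality \cite{Sim80,Lie80}, in the form of \cite{DT16}]\label{kSL}
For a zero-field ferromagnet on a finite graph and a vertex set $W$ with $x\in W$ and $y\notin W$,
\[\langle\sigma_x\sigma_y\rangle\le\sum_{u\in W,\,v\notin W}\langle\sigma_x\sigma_u\rangle_W\,J_{uv}\,\langle\sigma_v\sigma_y\rangle,\]
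where $\langle\cdot\rangle_W$ has free boundary condition.
\end{known}

\section*{Appendix II: Upper bounds for the mass}
In this appendix we prove Theorem \ref{thmopt}. For part (i) the field is built from dipoles, so we first bound the influence of a boundary condition on a dipole. Throughout, $\gamma=19/20$.

\subsection*{Gradient estimates}
\begin{lemma}\label{lemgrad}
At $\beta_c$ and zero field, $|\langle\sigma_{(0,1)}-\sigma_{(0,0)}\rangle^\xi_{\Lambda_n}|\le Cn^{-\gamma}$ for every boundary condition $\xi$.
\end{lemma}
\begin{proof}
Take $n$ large and $s=\lfloor n/\log^2n\rfloor$. It suffices to treat the rectangle $[-n,n]\times[-s,s]$, with arbitrary spins $\xi,\xi'$ on its bottom and top rows and arbitrary boundary condition on its short sides. By Lemma \ref{lemratio} and Theorem \ref{kcrit}(c), making the short sides free changes the expectation by at most $Ce^{-cn/s}\le n^{-2}$.

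Let $T$ be the symmetric row-to-row transfer matrix, normalized to have norm one. It is positive definite and has a positive unit eigenvector $\Omega$ with eigenvalue $1$. Let $\hat\sigma$ be multiplication by the middle spin of a row. For integers $|t|\le s$, the mean of $\sigma_{(0,t)}$ is
\[f(t)=(T^{s+t}\hat\sigma T^{s-t})(\xi,\xi')\big/T^{2s}(\xi,\xi').\]
This formula defines an entire function of $t$.

For $j\in\{s,2s\}$, Lemma \ref{lemratio} and Theorem \ref{kcrit}(c) show that $T^j(\xi,\xi')T^j(\alpha,\alpha')$ and $T^j(\xi,\alpha')T^j(\alpha,\xi')$ agree up to a factor $\kappa=e^{C\log^2n}$. Summing against $\Omega(\alpha)\Omega(\alpha')$, we see that $T^j(\xi,\xi')$ and $\Omega(\xi)\Omega(\xi')$ agree up to the same factor, for all $\xi,\xi'$. So for complex $|t|\le s/2$, Cauchy--Schwarz gives
\[|f(t)|\le\sqrt{T^s(\xi,\xi)\,T^s(\xi',\xi')}\big/T^{2s}(\xi,\xi')\le\kappa^2 .\]

Let $m=\lfloor s/4\rfloor$. By Cauchy's estimates, the Taylor polynomial $F$ of $f$ of some degree $j\le C\log^2n$ is within $n^{-2}$ of $f$ on $[-m,m]$. Thus $|F|\le2$ at the integers of this interval. With the supremum norm on $[-m,m]$, Markov's inequality for polynomials gives $\|F'\|\le j^2\|F\|/m$. Hence $\|F\|\le2+j^2\|F\|/m$, and so $\|F\|\le4$. Therefore $|f(1)-f(0)|\le4j^2/m+2n^{-2}\le Cn^{-1}\log^6n$.
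\end{proof}

Let $\mathcal M$ be the perfect matching formed by the edges $e=\{u,v\}$ with $u=(i,2j)$ and $v=(i,2j+1)$. Write $\nabla_e=\sigma_v-\sigma_u$, $\sigma_e=\sigma_u\sigma_v$ and $\Lambda_n(e)=\Lambda_n(u)$. A \emph{dipole model} is obtained from the critical zero-field model by adding
\[\sum_{e\in\mathcal M}(y_e\nabla_e-k_e\sigma_e),\qquad|y_e|\le H,\quad0\le k_e\le H^2,\]
to the exponent. For small $H$, Lemmas \ref{lembasic} and \ref{lemratio} apply to it.

\begin{lemma}\label{lemdipole}
Let $H$ be small. In every dipole model, the conditional mean of $\nabla_e$ given the spins outside $\Lambda_r(e)$, $r\ge1$, has oscillation at most
\[\omega(r):=C\big(r^{-\gamma}+H^{11/14}r^{-1/8}\big).\]
\end{lemma}
\begin{proof}
Let $\Gamma(r)$ be the supremum of the absolute value of this conditional mean, over all dipole models, edges and boundary conditions. Put $\Gamma(r)=2$ for $r<1$. The function $\Gamma$ is non-increasing.

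Fix a model and a boundary condition outside $\Lambda_n(e)$, with $n\ge16$. Multiply $y_f$ and $k_f$ by $t\in[0,1]$ for all $f\in\mathcal M$ meeting $\Lambda_{n/2}(e)$. At $t=0$, Lemma \ref{lemgrad} bounds the mean of $\nabla_e$ by $C_2n^{-\gamma}$. If $f$ is at supremum distance $r$ from $e$, conditioning outside the boxes of radius $r/4$ around $e$ and $f$ gives
\[|\Cov(\nabla_e,\nabla_f)|\le2\Gamma(r/4)^2,\qquad|\Cov(\nabla_e,\sigma_f)|\le2\Gamma(r/4).\]
Integrating the derivative in $t$, we obtain
\[\Gamma(n)\le C_2n^{-\gamma}+C\sum_{r=1}^nr\big(H\Gamma(r/4)^2+H^2\Gamma(r/4)\big).\]

Enlarge $C_2$ so that $\Gamma(n)\le2C_2n^{-\gamma}$ for $n<16$. If this bound holds for all integers below $n$, the last term is at most $C(Hn^{2-2\gamma}+H^2n^{2-\gamma})$. That is at most $C_2n^{-\gamma}$ as long as $Hn^{2-\gamma}\le c$. By induction, $\Gamma(n)\le2C_2n^{-\gamma}$ for all $n\le n_*:=\lfloor cH^{-20/21}\rfloor$.

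This proves the lemma for $r\le4n_*$. For larger $r$, condition on the spins outside $\Lambda_{n_*}(e)$ and use \eqref{eqratio}. The oscillation is at most $Cn_*^{-\gamma}(n_*/r)^{1/8}\le CH^{11/14}r^{-1/8}$.
\end{proof}

\subsection*{Proof of Theorem \ref{thmopt}(i)}
By FKG and the law of total covariance,
\begin{equation}\label{eqsuper}
\langle\sigma_x;\sigma_z\rangle_g\ge\langle\sigma_x;\sigma_y\rangle_g\langle\sigma_y;\sigma_z\rangle_g .
\end{equation}
For $|g|\le1$, conditioning on all other spins shows that neighbouring spins have covariance at least $c$. Hence $\langle\sigma_x;\sigma_y\rangle_g\ge e^{-C|x-y|}$ for $x\ne y$, and we may assume that $H$ is small.

\emph{(1) The field.} Let $k=\frac12\log\cosh2H\le H^2$, so that $\cosh(H\nabla_e)=e^{k-k\sigma_e}$. Sample $\sigma$ from the dipole model $\nu$ with $y_e=0$ and $k_e=k$ for all $e$. Given $\sigma$, sample independent signs $(Y_e)_{e\in\mathcal M}$ with
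\[\mathbb P(Y_e=\pm1\mid\sigma)=\frac{e^{\pm H\nabla_e}}{2\cosh(H\nabla_e)}=\frac{1\pm\tau\nabla_e}2,\qquad\tau=\tfrac12\tanh2H .\]
Let $g$ equal $HY_e$ at the top end of $e$ and $-HY_e$ at its bottom end. Then $|g|\equiv H$, and the law of $g$ is invariant under horizontal shifts. By Bayes' formula, the law of $\sigma$ given finitely many of the $Y_e$ is a dipole model, with $y_e=HY_e$ and $k_e=0$ on the observed edges.

Let $L=\lceil\kappa H^{-2}\log(1/H)\rceil$ with $\kappa$ a small constant, and let $N=\lceil H^{-2}\log^2(1/H)\rceil$. Put $x=0$ and $y=(L,0)$. By Griffiths' inequality and Theorem \ref{knear}, we can fix $\kappa$ so that, for small $H$,
\begin{equation}\label{eqprior}
\Cov_\nu(\sigma_x,\sigma_y)\ge cL^{-1/4}e^{-CH^2L}\ge H^{0.51}.
\end{equation}

\emph{(2) One observation.} Observe $Y_e$ for the edges meeting $\Lambda_N$, in a fixed order. Let $\mathbb E_j$ and $\Cov_j$ refer to the law of $\sigma$ after $j$ observations. Write $m^j_x=\mathbb E_j\sigma_x$ and $G_j=\Cov_j(\sigma_x,\sigma_y)$. If $e$ is the $j$th edge, then for bounded $F$,
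\begin{equation}\label{eqbayes}
|\mathbb E_jF-\mathbb E_{j-1}F|=\frac{\tau|\Cov_{j-1}(F,\nabla_e)|}{1+Y_e\tau\mathbb E_{j-1}\nabla_e}\le2H|\Cov_{j-1}(F,\nabla_e)| .
\end{equation}
Take $F_j=(\sigma_x-m^{j-1}_x)(\sigma_y-m^{j-1}_y)$. Then $X_j=\mathbb E_jF_j-\mathbb E_{j-1}F_j$ is a martingale difference, and
\begin{equation}\label{eqG}
G_j-G_{j-1}=X_j-(m^j_x-m^{j-1}_x)(m^j_y-m^{j-1}_y).
\end{equation}

Let $r_x,r_y$ be the supremum distances from $e$ to $x,y$, and let $r=\max\{1,\min\{r_x,r_y\}\}$. Condition on the spins outside three boxes: one of radius $r/4$ around $e$, and those of radii $\min\{r_x,L\}/4$ and $\min\{r_y,L\}/4$ around $x$ and $y$. Boxes of radius less than $1$ are omitted. Use Lemma \ref{lemdipole} for the first box and Lemma \ref{lembasic} for the other two, and note that $\max\{r_x,r_y\}\ge L/2$. Then \eqref{eqbayes} gives
\[|m^j_x-m^{j-1}_x|\le b_j,\qquad|m^j_y-m^{j-1}_y|\le b_j,\qquad|X_j|\le b_jL^{-1/8},\]
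where $b_j=CH\omega(r)\min\{r,L\}^{-1/8}$. At most $Cr$ edges have a given value of $r$. Hence, for small $H$,
\[\sum_jb_j^2\le CH^2\big(1+H^{11/7}N^{7/4}L^{-1/4}\big)\le CH^{4/7}\log^4(1/H)\le H^{0.56},\]
and so $\sum_jb_j^2L^{-1/4}\le H^{1.06}$.

\emph{(3) All observations.} By Azuma's inequality, $\sum_jX_j\ge-H^{0.52}$ except with probability at most $p_H=\exp(-H^{-0.02}/2)$. In that case \eqref{eqprior} and \eqref{eqG} show that the final value of $G_j$ is at least $H^{0.51}/2$.

The final law of $\sigma$ and the Gibbs measure in the field $g$ have the same conditional laws in $\Lambda_N$. By \eqref{eqdecay} and a monotone coupling, their laws of $(\sigma_x,\sigma_y)$ differ by at most $Ce^{-cH^2N}\le H$ in total variation. Thus $\langle\sigma_x;\sigma_y\rangle_g\ge H$ with probability at least $1-p_H$.

The variables $W_i=-\log\langle\sigma_{(iL,0)};\sigma_{((i+1)L,0)}\rangle_g$ form a stationary sequence with values in $[0,CL]$. Their mean is at most $\log(1/H)+CLp_H\le2\log(1/H)$. By the ergodic theorem, there is a realization of $g$ for which their averages converge to a limit at most $2\log(1/H)$. For this $g$, \eqref{eqsuper} gives
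\[\liminf_{n\to\infty}\frac1n\log\langle\sigma_0;\sigma_{(n,0)}\rangle_g\ge-\frac{2\log(1/H)}L\ge-\frac2\kappa H^2 .\]
This proves part (i).\qed

\subsection*{Proof of Theorem \ref{thmopt}(ii)}
The scale here is the one found in \cite{DHX23} for $\ell=1$. Let $N=\lfloor\kappa(H\ell)^{-8/7}\rfloor$ and $L=\lfloor N/M\rfloor$, with $\kappa$ a small constant and $M$ a large one. Put $x=0$ and $y=(L,0)$. If $\ell H^{8/15}$ is small enough, then $N\ge10M\ell$.

Let $V\subseteq\Lambda_{2N}$ be the union of the $\ell$-squares meeting $\Lambda_N$. Let $G$ be the critical zero-field two-point function on $V$ with free boundary condition. For each $\ell$-square $Q\subseteq V$, add a spin $s_Q$ coupled with strength $H$ to every site of $Q$. Call the resulting zero-field ferromagnet $\nu$. Given $s=(s_Q)$, the spins in $V$ form the critical model with field $Hs_Q$ on $Q$. Let $m_x=\nu(\sigma_x\mid s)$.

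Reveal the $s_Q$ one at a time. By Theorem \ref{kDSS}, the two possible values of the conditional mean of $\sigma_x$ after revealing $s_Q$ differ by at most $2v_Q$, where $v_Q=\nu(\sigma_xs_Q)$. Hence $\nu(m_x^2)\le\sum_Qv_Q^2$. Define
\[\Sigma_{QQ'}=\nu(s_Qs_{Q'}),\qquad A_{QQ'}=H^2\sum_{u\in Q,\,u'\in Q'}G(u,u'),\qquad v^0_Q=H\sum_{u\in Q}G(x,u).\]
Theorem \ref{kSL} with $W=V$ gives $v\le\Sigma v^0$ entrywise. Applied first to the single spin $s_Q$ and then with $W=V$, it also gives $\Sigma\le\mathrm{Id}+A\Sigma$.

By Theorem \ref{kcrit}(a), the row sums of $A$ are at most $CH^2\ell^2N^{7/4}\le C\kappa^{7/4}\le1/2$. So the symmetric matrix $\Sigma$ has row sums, and hence norm, at most $2$. Therefore
\[\nu(m_x^2)\le4\sum_Q(v_Q^0)^2\le CH^2\ell^2N^{3/2}\le C\kappa^{7/4}L^{-1/4},\]
and the same holds for $y$. By Griffiths' inequality and Theorem \ref{kcrit}(a), for small $\kappa$,
\[\nu\big(\Cov(\sigma_x,\sigma_y\mid s)\big)\ge G(x,y)-\nu(m_xm_y)\ge c_2L^{-1/4},\]
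with $c_2>0$ independent of $M$. Choose $s$ with $\Cov(\sigma_x,\sigma_y\mid s)\ge c_2L^{-1/4}$. Let $g=Hs_Q$ on each $Q\subseteq V$, and $g=H$ outside $V$.

By \eqref{eqratio}, the laws of $\sigma_{\Lambda_{2L}}$ under $\nu(\cdot\mid s)$ and under the Gibbs measure in the field $g$ differ by at most $CM^{-1/8}$ in total variation. As in Lemma \ref{lembasic}, under both measures the covariance of $\sigma_x$ and $\sigma_y$ equals that of the same two functions of $\sigma_{\Lambda_{2L}}$, each of oscillation at most $CL^{-1/8}$. The two covariances thus differ by at most $CM^{-1/8}L^{-1/4}$. For large $M$ we get $\langle\sigma_x;\sigma_y\rangle_g\ge\frac12c_2L^{-1/4}$.\qed

\end{document}
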